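\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[The diagonal action need not be measure rigid]{The diagonal action on $\SL_3(\R)/\Gamma$\\ need not be measure rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-uniform lattice in $\SL_3(\R)$, no conjugate of which is commensurable with $\SL_3(\Z)$. We prove that the full diagonal group has an ergodic invariant probability measure on $\SL_3(\R)/\Gamma$ which is singular and gives no mass to any orbit of a proper closed subgroup. Thus the measure rigidity conjecture of Katok--Spatzier and Margulis fails on these spaces. The same holds for suitable lattices in $\SL_n(\R)$, for every $n\ge3$. The measures are obtained from a torus extension of the horocycle flow, by means of the twisted homology of a punctured torus.
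\end{abstract}

\maketitle

\section{Introduction}

Let $G=\SL_n(\R)$, let $\Gamma$ be a lattice in $G$, and let $A\subset G$ be the group of positive diagonal matrices. We call an $A$-invariant ergodic probability measure $\mu$ on $G/\Gamma$ {\sl exotic\/} if it is not the Haar measure and
\begin{equation}\label{exotic}
\mu(Ly)=0\quad\text{for every proper closed subgroup $L\subset G$ and every $y\in G/\Gamma$.}
\end{equation}

For $n=2$ such measures are plentiful. More generally, one-parameter diagonal flows have a wealth of atypical orbits. The model case is that of badly approximable vectors, which correspond to bounded orbits in $\SL_n(\R)/\SL_n(\Z)$. Broderick, Fishman, Kleinbock, Reich and Weiss \cite{BFKRW} showed that these vectors form a hyperplane absolute winning set, so that countably many $C^1$-diffeomorphic images of it still meet in a set of full dimension. This is now known for weighted vectors \cite{BNY} and weighted matrices \cite{Wu1}; see \cite{AGK, Wu2} for other homogeneous spaces.

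When $n\ge3$ the full group $A$ has been expected to behave in the opposite way. The conjecture of Katok and Spatzier \cite{KS} and Margulis \cite{Ma} allows an ergodic $A$-invariant probability measure only two possibilities. Either it is homogeneous, or it lives on a closed orbit of a subgroup $L\supset A$, and this orbit has an algebraic factor on which $A$ acts through a one-parameter group. The second case occurs in an example of Rees on a quotient of $\SL_3(\R)$, see \cite{EK}, and it forces $L\ne G$. The conjecture therefore implies that {\it there are no exotic measures when $n\ge3$}.

Under positive entropy assumptions this picture has been confirmed \cite{EK, EKL, EL}, with the consequence that the exceptions to Littlewood's conjecture have Hausdorff dimension zero. The parallel conjecture on orbit closures was disproved by Maucourant \cite{Mau} and Shapira \cite{Sh}, and recently, in a much stronger form and with bounded orbits, by Wang and Wei \cite{WW}. Rigidity is also known to fail over some function fields \cite{ANL, HS}. These counterexamples concern orbit closures or positive characteristic. Here we treat invariant measures in the basic real case:

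\begin{thm}\label{three}
Let $\Gamma$ be a non-uniform lattice in $\SL_3(\R)$, no conjugate of which is commensurable with $\SL_3(\Z)$. Then $\SL_3(\R)/\Gamma$ carries an exotic measure.
\end{thm}

The construction works in every dimension. Let $K\subset\R$ be a real quadratic field, with ring of integers $\cO$ and nontrivial automorphism $\sigma$. For a matrix $\gamma$ over $K$, let $\gamma^*$ be the transpose of $\sigma(\gamma)$. If $h\in\GL_n(K)$ is {\sl Hermitian}, that is, $h^*=h$, put
$$U_h=\{\gamma\in\GL_n(\cO):\gamma^*h\gamma=h\},\qquad \Gamma_h=U_h\cap G.$$
By the theorem of Borel and Harish-Chandra, $\Gamma_h$ is a lattice in $G$; see \cite[Chapter 6]{Mo}.

\begin{thm}\label{general}
For every $n\ge3$ and every real quadratic field $K$ there is a Hermitian $h\in\GL_n(K)$ with the following property. If a lattice $\Gamma\subset G$ is commensurable with a conjugate of $\Gamma_h$, then $G/\Gamma$ carries an exotic measure which gives full mass to a set of Hausdorff dimension $n-1=\dim A$. When $n$ is odd, every Hermitian $h\in\GL_n(K)$ has this property.
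\end{thm}

Our method does not reach $\SL_n(\Z)$ or uniform lattices, and it does not decide Littlewood's conjecture.

The idea is to mark $n$ points on a torus carrying an irrational linear flow, and to twist the homology of their complement by a unit of $K$. The trajectories leaving the marked points give $n$ coordinates on this homology, and hence a point of $G/\Gamma$. Sliding the marked points along their trajectories only rescales the coordinates, so it moves this point along its $A$-orbit. On the other hand, the sliding is a unipotent action on a space of finite volume, and so it returns with positive frequency.

Several ingredients have well-known antecedents. Hermitian forms on twisted homology are used by Deligne and Mostow \cite{DM}, and for surfaces of positive genus by Veech \cite{Ve}. Specializing a unitary representation of a braid group at a real unit in order to make it discrete is a known device \cite{Sq, Sc}. Summing along an infinite trajectory with exponential weights comes from Novikov's Morse theory \cite{No}. The sliding is modelled on the real Rel deformation of translation surfaces, see \cite{MW}.

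In \S\ref{rays} we describe the construction and state three theorems about it, which are proved in \S\ref{proofs}. The measures are built in \S\ref{meas}. Some remarks and open questions are collected in \S\ref{remarks}.

\section{Cuts and rays}\label{rays}

Fix $n\ge3$, the field $K$, and a unit $\eps\in\cO$ with $\eps>1$ and $\sigma(\eps)=\eps^{-1}$. Let $\T^2=\R^2/\Z^2$, and write $p\wedge q$ for the determinant of $p,q\in\R^2$. The intersection number $c\cdot c'$ of oriented curves on $\T^2$ counts each crossing with the sign of $\dot c\wedge\dot c'$.

For $w=(w_1,\dots,w_{n-1})\in(\R^2)^{n-1}$, let $z_i\in\T^2$ be the image of $w_i$, and put $z_n=0$. Let $\cW$ be the set of $w$ for which $z_1,\dots,z_n$ are distinct. It is connected, being the complement of a locally finite union of affine subspaces of codimension two. For $w\in\cW$ set
$$S_w=\T^2\smallsetminus\{z_1,\dots,z_n\},\qquad W=w_1+\dots+w_{n-1}.$$
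The images in $\T^2$ of the oriented segments $[0,w_i]$ are the {\sl cuts}, and $C_w$ denotes their sum. A small loop around $z_i$ has intersection number $\pm1$ with $C_w$ if $i<n$, and $\pm(n-1)$ if $i=n$. In particular this number is never zero.

Let $\cL_w$ be the local system on $S_w$ whose fibre away from the cuts is $\cO$, and in which transport along a path $c$ is multiplication by $\eps^{c\cdot C_w}$. We record the coefficient of a path at its initial point, so that a path $c$ from $p$ to $p'$ has twisted boundary $\partial c=\eps^{c\cdot C_w}p'-p$. Put $H_w=H_1(S_w;\cL_w)$.

Since $\sigma(\eps)\eps=1$, transport preserves the pairing $\sigma(\lambda)\lambda'$ on the fibres. Intersection of twisted cycles therefore defines a skew-Hermitian form on $H_w$. We make it Hermitian by multiplying by a fixed nonzero $\delta\in\cO$ with $\sigma(\delta)=-\delta$.

\begin{lem}\label{module}
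The $\cO$-module $H_w$ is free of rank $n$, the form is nondegenerate, and the isometry class of $H_w$ does not depend on $w\in\cW$.
\end{lem}

\begin{proof}
The group $\pi_1(S_w)$ has a free basis of $n+1$ elements, the first of which is a loop around $z_1$. Multiplying the others by powers of the first, we may assume that they have intersection number zero with $C_w$. Then $H_w$ is the kernel of the map $(\eps^{\pm1}-1,0,\dots,0):\cO^{n+1}\to\cO$, which is free of rank $n$.

The monodromy around each puncture differs from $1$, so circles around the punctures have no twisted homology over $K$. Thus absolute homology agrees over $K$ with homology relative to the ends of $S_w$, and Poincar\'e--Lefschetz duality gives nondegeneracy.

Finally, a path from $w$ to $w'$ in $\cW$ extends to an isotopy of $\T^2$. The isotopy carries $C_w$ to a chain with the same boundary and the same total displacement as $C_{w'}$. The difference of the two chains is then null-homologous in $\T^2$, so the isotopy identifies the local systems, together with their pairings.
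\end{proof}

We define $h$ to be the Gram matrix of a basis of one of the modules $H_w$. A {\sl marking\/} of $H_w$ is a basis with Gram matrix $h$. Markings exist for all $w$, and any two differ by an element of $U_h$.

Next we add a direction. Let
$$\cP=\{\omega=(v,w)\in\R^2\times(\R^2)^{n-1}: v\wedge W=1\}.$$
The sets $p+\R v\subset\T^2$ are the {\sl leaves}. Say that $\omega$ is {\sl generic\/} if $v$ has irrational slope and $z_1,\dots,z_n$ lie on $n$ different leaves. The group $\R^{n-1}$ acts on $\cP$ by sliding:
$$x\omega=(v,\,w_1+x_1v,\dots,w_{n-1}+x_{n-1}v).$$
This commutes with the action of the group $\Delta$ of maps
$$(v,w)\mapsto\big(Mv,\,M(w_1+k_1),\dots,M(w_{n-1}+k_{n-1})\big),$$
where $M\in\SL_2(\Z)$, $k_i\in\Z^2$ and $\sum k_i=0$. Both actions preserve genericity.

The matrix with columns $v,W$, together with $w_1,\dots,w_{n-2}$, identifies $\cP$ with $\SL_2(\R)\times(\R^2)^{n-2}$. Both actions preserve the product $m$ of Haar and Lebesgue measures, and $m$-almost every point is generic. The group $\Delta$ acts freely and properly discontinuously, and $\Omega=\Delta\backslash\cP$ is a torus bundle over $\SL_2(\Z)\backslash\SL_2(\R)$. We can therefore normalize $m$ so that $m(\Omega)=1$. Since $x$ replaces $W$ by $W+(\sum x_i)v$, the action on $\Omega$ covers the horocycle flow.

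All the estimates on intersection numbers that we need follow from the next lemma. Given $\omega$, a segment with displacement $p$ is said to have {\sl width\/} $|p\wedge W|$ and {\sl height\/} $|v\wedge p|$.

\begin{lem}\label{count}
Let $\omega$ range over a compact set of generic points, and fix $B>0$. If two transverse segments on $\T^2$ have displacements $p,q$, heights at most $B$ and widths at most $T$, then their intersection number is $p\wedge q+o(T)$, uniformly as $T\to\infty$. Crossings at endpoints may be counted or not.
\end{lem}

\begin{proof}
The crossings correspond to the points of $\Z^2$ in a parallelogram $Q$ with sides $p$ and $-q$, and all have the sign of $p\wedge q$. Fix $\eta>0$. As $v$ has irrational slope, the Euclidean algorithm gives a basis of $\Z^2$ whose vectors have heights less than $\eta$. By compactness finitely many bases serve for all $\omega$, so their widths are bounded by some $R$. Tile the plane by the cells of such a basis. Width and height are measured in area-preserving coordinates, so the cells meeting a given side of $Q$ have total area at most $4\eta T+4RB+16R\eta$. Hence $\#(Q\cap\Z^2)$ differs from the area of $Q$ by at most $16\eta T+O_\eta(1)$.
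\end{proof}

Since $v\wedge W=1$, the lemma shows that
\begin{equation}\label{drift}
c\cdot C_w=t+o(t)\quad\text{for every leaf segment $c$ with displacement $tv$, as $t\to+\infty$.}
\end{equation}

Let $\omega$ be generic. The {\sl rays\/} $\rho_i(t)=z_i+tv$, $t>0$, are disjoint simple curves in $S_w$, transverse to the cuts. Let $N_i(t)$ be the intersection number of $\rho_i|_{(0,t]}$ with $C_w$. Then $s_i=\eps^{N_i(t)}$ is a flat section of $\cL_w$ along $\rho_i$.

Call a polygonal path $c$ in $S_w$ {\sl admissible\/} if its vertices, including its endpoints, lie off the cuts and the rays. Define
\begin{equation}\label{r}
r_i(c)=\sum_{y=\rho_i(t)}\pm\,\eps^{\,c_y\cdot C_w-N_i(t)}\in\R.
\end{equation}
The sum is over the crossings $y$ of $c$ with $\rho_i$, taken with their signs, and $c_y$ is the part of $c$ preceding $y$. In other words, each term is the coefficient of $c$ at $y$ divided by $s_i(y)$; this ratio makes sense also when $y$ lies on a cut.

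Two transverse segments of bounded length cross a bounded number of times. So \eqref{drift} gives the following bound, uniformly for admissible segments $c$ of bounded length and for $\omega$ in a compact set of generic points:
\begin{equation}\label{tail}
\text{the absolute values of the terms of \eqref{r} with $t\ge T$ sum to $O(\eps^{-T/2})$.}
\end{equation}

Extend $r_i$ linearly to twisted chains. It is unchanged by subdivision. It vanishes on the twisted boundary of a small admissible triangle contained in $S_w$, because each passage of $\rho_i$ through the triangle contributes two opposite terms. Since admissible vertices are dense, $r_i$ induces a linear functional
$$\ell_i=\ell_i^{\,\omega}:H_w\otimes_\cO\R\to\R.$$

\begin{thm}\label{indep}
Let $\omega=(v,w)$ be generic.
\begin{itemize}
\item[(a)] The functionals $\ell_1^{\,\omega},\dots,\ell_n^{\,\omega}$ are linearly independent.
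\item[(b)] Let $\omega'=(v',w)$ be generic, with $v'\ne v$. If $i\in I\subsetneq\{1,\dots,n\}$, then $\ell_i^{\,\omega'}$ is not in the span of $\{\ell_k^{\,\omega}:k\in I\}$.
\end{itemize}
\end{thm}

Let $G^\pm$ be the group of real matrices of determinant $\pm1$, identified with $\GL_n(\R)/\R_{>0}$. Let $\Gamma^\pm$ be the image of $U_h$ in $G^\pm$. The determinants of elements of $U_h$ are units of $\cO$, so $\eps^\Z\Gamma_h$ has finite index in $U_h$, and $\Gamma_h$ has finite index in $\Gamma^\pm$. Put $\cX=G^\pm/\Gamma^\pm$.

If $\omega$ is generic and $\beta_1,\dots,\beta_n$ is a marking of $H_w$, then the matrix $\big(\ell_i(\beta_j)\big)_{i,j}$ is invertible by part (a). It defines a point
$$\Phi(\omega)\in\cX$$
which does not depend on the marking.

For $b\in\R^{n-1}$, let $a(b)\in A$ be the positive multiple of $\diag(\eps^{b_1},\dots,\eps^{b_{n-1}},1)$ with determinant one. We use the maximum norm on $\R^{n-1}$. The next theorem says that $\Phi$ turns sliding into the action of $A$, up to a controlled change of time.

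\begin{thm}\label{slide}
For every compact set $\Omega_0\subset\cP$ of generic points there is $R>0$ such that the following holds. If $\omega,\omega''\in\Omega_0$, $x\in\R^{n-1}$ and $\omega''\in\Delta x\omega$, then
$$\Phi(\omega'')=a(b)\Phi(\omega)\quad\text{for some $b\in\Z^{n-1}$ with }\|b-x\|\le\tfrac12\|x\|+R.$$
\end{thm}

It remains to see that the image of $\Phi$ is small, but not for an algebraic reason. Call $g\in G^\pm$ {\sl transcendental\/} if, for every coordinate subspace $V$ of $\R^n$ other than $0$ and $\R^n$, the subspace $g^{-1}V$ is not defined over $\overline\Q$.

\begin{thm}\label{thin}
There are a compact set $\Omega_0\subset\cP$ of generic points, which has positive measure and maps injectively to $\Omega$, and a continuous map $g:\Omega_0\to G^\pm$ with $\Phi(\omega)=g(\omega)\Gamma^\pm$, such that $g(\Omega_0)$ has box dimension zero and consists of transcendental matrices.
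\end{thm}

\section{Proof of Theorems \ref{indep}, \ref{slide} and \ref{thin}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{indep}]
In each part we suppose that a linear relation holds, and consider the corresponding combination
$$r=\sum_{k=1}^n\lambda_kr_k\quad\text{in (a)},\qquad r=r_i'-\sum_{k\in I}\lambda_kr_k\quad\text{in (b)}.$$
Here $r_i'$ is attached to the ray $\rho_i'$ of $\omega'$. Let $S^\circ$ be the set of points of $S_w$ lying off the cuts and all the rays under consideration. We use only paths with vertices in $S^\circ$.

The functional $r$ vanishes on twisted cycles, so it factors through $\partial$. That is, there is a function $\psi:S^\circ\to\R$ such that
\begin{equation}\label{cobound}
r(c)=\eps^{c\cdot C_w}\psi(p')-\psi(p)\quad\text{for every path $c$ from $p$ to $p'$.}
\end{equation}
Any two points of $S^\circ$ are joined by a path made of two segments of bounded length. On such paths both $r(c)$ and $c\cdot C_w$ are bounded. Hence $\psi$ is bounded.

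Call $p\in S^\circ$ {\sl regular\/} if its leaf $p+\R v$ contains no puncture. Regular points are dense. For such $p$, let $c_T$ be the leaf segment from $p-Tv$ to $p$; its initial point lies in $S^\circ$ for all but countably many $T$. By \eqref{cobound}, \eqref{drift} and the boundedness of $\psi$,
\begin{equation}\label{psi}
\psi(p)=\lim_{T\to\infty}\eps^{-c_T\cdot C_w}\,r(c_T).
\end{equation}
Note that $r_k(c_T)=0$ for all $k$, because $c_T$ meets none of the rays $\rho_k$.

In case (a) it follows that $\psi$ vanishes at regular points. So $r(c)=0$ for every segment $c$ with regular endpoints. Let such segments cross $\rho_k$ and shrink to a point $\rho_k(t)$ off the cuts. The times of all their other crossings with the rays tend to infinity. By \eqref{tail}, $r(c)\to\pm\lambda_k\eps^{-N_k(t)}$, and so $\lambda_k=0$.

In case (b), formula \eqref{psi} writes $\psi(p)$ as a sum over the crossings of $\rho_i'$ with the backward half-leaf of $p$. The vectors $v,v'$ are not parallel, since $v\wedge W=v'\wedge W=1$, and every term has the sign of $v\wedge v'$. The flow in direction $v$ is minimal, so every backward half-leaf crosses $\rho_i'([1,2])$ within a bounded time. This crossing alone shows that
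\begin{equation}\label{lower}
\inf\{|\psi(p)|:p\text{ regular}\}>0.
\end{equation}
Now choose $j\notin I$. Let $c$ be a small triangular loop around $z_j$, based at a regular point $p$. None of the rays occurring in $r$ starts at $z_j$ or passes through it. By \eqref{tail}, $r(c)\to0$ as the triangle shrinks. But \eqref{cobound} gives $r(c)=(\eps^{c\cdot C_w}-1)\psi(p)$, where $c\cdot C_w$ is a fixed nonzero integer. This contradicts \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slide}]
Write $\omega=(v,w)$ and $\omega''=M\omega'$, where $M\in\SL_2(\Z)$ and
$$\omega'=(v,w'),\qquad w_i'=w_i+x_iv+k_i,\qquad k_i\in\Z^2,\quad\sum k_i=0.$$
The map $M$ preserves orientation and carries the cuts and rays of $\omega'$ to those of $\omega''$. Hence $\Phi(\omega'')=\Phi(\omega')$. Objects attached to $\omega'$ will carry a prime.

We have $W'=W+(\sum x_i)v$. Since $\omega''\in\Omega_0$, the numbers $v\wedge w_i'$ and $w_i'\wedge W'$ are bounded. Therefore, with respect to $\omega$, the cuts of $\omega'$ have bounded height and width $O(1+\|x\|)$. We may thus apply Lemma \ref{count} to them, with $T=O(1+\|x\|)$.

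Put $x_n=0$, and let $J_i$ be the oriented leaf segment from $z_i$ to $z_i'=z_i+x_iv$. By genericity these are disjoint arcs, possibly reduced to points. The slit torus $S=\T^2\smallsetminus\bigcup J_i$ is contained in both $S_w$ and $S_{w'}$, and both inclusions are homotopy equivalences. The chain
$$D=C_w+J_1+\dots+J_{n-1}-C_{w'}$$
is closed and has total displacement $W+(\sum x_i)v-W'=0$. So it is null-homologous, and there is a locally constant integer-valued function $F$ on the complement of its segments such that
$$F(p')-F(p)=c\cdot D\quad\text{for every path $c$ from $p$ to $p'$.}$$
Take $c$ to be a segment of bounded length in general position, and apply Lemma \ref{count} to $c$ and each segment of $D$. The main terms cancel, since the displacements of these segments add up to zero. Thus
\begin{equation}\label{osc}
\max F-\min F=o(\|x\|)+O(1).
\end{equation}
Here and below the error terms are uniform in $\omega,\omega''\in\Omega_0$.

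Paths in $S$ do not meet the $J_i$. Hence multiplication by $\eps^{-F}$ is an isomorphism $f:\cL_w|_S\to\cL_{w'}|_S$. It preserves the pairings, so it induces an isometry $f:H_w\to H_{w'}$, which takes markings to markings.

Inside $S$ the rays $\rho_i$ and $\rho_i'$ coincide. Therefore $f(s_i)=\eps^{b_i}s_i'$ for an integer $b_i$. Computing with cycles contained in $S$, we get $\ell_i'\circ f=\eps^{b_i}\ell_i$. Choose the additive constant in $F$ so that $b_n=0$. Then $\Phi(\omega')=a(b)\Phi(\omega)$, where $b=(b_1,\dots,b_{n-1})$.

To estimate $b_i$, choose a point $p_i=\rho_i(t_i)=\rho_i'(t_i-x_i)$ off both systems of cuts, with $0<t_i-\max(x_i,0)<1$. By Lemma \ref{count} and $v\wedge W=v\wedge W'=1$,
$$b_i=N_i(t_i)-N_i'(t_i-x_i)-F(p_i)=x_i-F(p_i)+o(\|x\|)+O(1).$$
Subtracting the same formula for $i=n$ and using \eqref{osc}, we obtain $b_i=x_i+o(\|x\|)+O(1)$. This implies the theorem.
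\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
Choose $w^*\in\cW$ made of short, pairwise non-parallel vectors with nonzero sum. Represent a marking $\beta_1,\dots,\beta_n$ of $H_{w^*}$ by polygonal cycles in general position with respect to each other and to the cuts. For $w$ in a small ball $\mathcal U$ around $w^*$, the same paths with the same coefficients form a marking of $H_w$.

Let $\cG_w$ be the graph formed by these paths and the cuts of $w$, with a vertex at every puncture, corner and crossing. If $\mathcal U$ is small enough, the combinatorial type of $\cG_w$ is constant, and its vertices are Lipschitz functions of $w$. For generic $\omega=(v,w)$ with $w\in\mathcal U$, put
$$P(\omega)=\big(\ell_i^{\,\omega}(\beta_j)\big)_{i,j},\qquad g(\omega)=|\det P(\omega)|^{-1/n}P(\omega).$$
These are Borel functions of $\omega$.

Fix $w\in\mathcal U$. We claim that almost every $v$ on the line $v\wedge W=1$ has the following properties:
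\begin{itemize}
\item[(i)] $\omega$ is generic, $v$ is not parallel to any edge of $\cG_w$, and no ray contains a vertex of $\cG_w$;
\item[(ii)] for some $\kappa>0$, one has $\dist(\rho_i(t),q)\ge\kappa t^{-2}$ for all $i$, all $t\ge1$ and all vertices $q$;
\item[(iii)] $g(\omega)$ is transcendental.
\end{itemize}
Property (i) excludes countably many $v$. For (ii), lift the ray to the plane. There are $O(4^k)$ lifts of vertices at distance between $2^k$ and $2^{k+1}$ from its origin. The directions which pass within $4^{-k}$ of a given one have measure $O(8^{-k})$. The Borel--Cantelli lemma, together with (i), now gives (ii).

For (iii), note that the subspaces $g(\omega)^{-1}V$ in question are the spaces $\bigcap_{i\in I}\ker\ell_i^{\,\omega}$, where $I$ is nonempty and proper, written in the basis $\beta_1,\dots,\beta_n$. By Theorem \ref{indep}(b), for each $I$ different generic $v$ give different subspaces. Only countably many subspaces are defined over $\overline\Q$, so (iii) excludes countably many further $v$.

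By Fubini's theorem and inner regularity, there is a compact set $\Omega_0$ of positive measure on which (i)--(iii) hold with a single $\kappa$. Shrinking it, we may assume that it maps injectively to $\Omega$.

Let $T\ge2$, and let $\omega,\omega'\in\Omega_0$ be at distance at most $\kappa'T^{-3}$, where $\kappa'>0$ is a small constant. Move $(v,w)$ linearly from $\omega$ to $\omega'$. The vertices, and the points $\rho_i(t)$ with $t\le T$, move by $O(\kappa'T^{-2})$. If $\kappa'$ is small enough, then $\rho_i((0,T])$ meets no vertex during this motion: for $t\ge1$ this follows from (ii), and for $t\le1$ from (i) and compactness. For the same reason as the latter, the angles between $v$ and the edges stay bounded below.

Consequently the $i$th rays of $\omega$ and $\omega'$ cross the same edges, in the same order and with the same signs, apart from crossings after time $T-1$. This sequence of crossings determines the corresponding terms of $\ell_i(\beta_j)$. By \eqref{tail},
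$$\|P(\omega)-P(\omega')\|=O(\eps^{-T/2}).$$
So $P$ is continuous on $\Omega_0$. Then $|\det P|$ is bounded below there, and $g$ satisfies the same estimate. It follows that for every $T$ the set $g(\Omega_0)$ is covered by $O(T^{6n})$ sets of diameter $O(\eps^{-T/2})$. Hence it has box dimension zero.
\end{proof}

\section{Measures and the proof of Theorems \ref{three} and \ref{general}}\label{meas}

Take $\Omega_0$ as in Theorem \ref{thin}, and regard it also as a subset of $\Omega$. The set $Z=\Phi(\Omega_0)\subset\cX$ is compact.

\begin{prop}\label{mass}
There is a finite measure $\nu$ on $\cX$, invariant under $a(\Z^{n-1})$, with $\nu(Z)>0$.
\end{prop}

\begin{proof}
Points of $Z$ have trivial stabilizer in $A$. Indeed, suppose that $g^{-1}ag\in\Gamma^\pm$, where $a\in A$ is not the identity, and let $V$ be an eigenspace of $a$. Then $g^{-1}V$ is an eigenspace of a matrix with algebraic entries, so $g$ is not transcendental.

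Let $\omega\in\Omega_0$, and call $x\in\Z^{n-1}$ a {\sl return\/} if $x\omega\in\Omega_0$ in the space $\Omega$. By Theorem \ref{slide}, each return determines a unique $b(x,\omega)\in\Z^{n-1}$ with
$$\Phi(x\omega)=a\big(b(x,\omega)\big)\Phi(\omega),$$
where $\Phi$ is evaluated at the representative in $\Omega_0$. Moreover $\|b(x,\omega)-x\|\le\frac12\|x\|+R$. If two returns satisfy $b(x,\omega)=b(x',\omega)$, then $b(x'-x,x\omega)=0$, and so $\|x'-x\|\le2R$. Thus $x\mapsto b(x,\omega)$ is at most $E$-to-one, where $E=(4R+1)^{n-1}$. Also $\|b(x,\omega)\|\le N$ whenever $\|x\|\le N/2$ and $N\ge4R$.

Consider the measures
$$\nu_N=\frac1{(2N+1)^{n-1}}\sum_{b\in\Z^{n-1},\ \|b\|\le N}a(b)_*\Phi_*\big(m|_{\Omega_0}\big),$$
each of total mass $m(\Omega_0)$. For $N\ge4R$ the previous paragraph gives
$$\nu_N(Z)\ge\frac1{E(2N+1)^{n-1}}\sum_{x\in\Z^{n-1},\ \|x\|\le N/2}m\{\omega\in\Omega_0:x\omega\in\Omega_0\}.$$
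By the mean ergodic theorem, the average of the summands tends to a limit which is at least $m(\Omega_0)^2$. Hence $\liminf\nu_N(Z)>0$. Any weak-$*$ limit point $\nu$ of the $\nu_N$ is invariant under $a(\Z^{n-1})$, and $\nu(Z)>0$ because $Z$ is compact.
\end{proof}

The next lemma excludes intermediate subgroups.

\begin{lem}\label{noorbit}
Let $\Gamma\subset G$ be commensurable with $\Gamma_h$, and let $\mu$ be an ergodic $A$-invariant probability measure on $G/\Gamma$. Suppose that $\mu$-almost every point has the form $g\Gamma$ with $g$ transcendental. Then $\mu$ satisfies \eqref{exotic}.
\end{lem}

\begin{proof}
Suppose that $\mu(Ly)>0$ for a proper closed subgroup $L$. By invariance and Fubini's theorem, there is $y'\in Ly$ such that $ay'\in Ly'$ for a set of $a\in A$ of positive Haar measure. The stabilizer of $y'$ is countable, so a single right coset of $L$ meets $A$ in positive measure. Then $L\cap A$ is open in $A$, and hence $L\supset A$. By ergodicity $\mu(Ly)=1$.

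The Lie algebra $\mathfrak l$ of $L$ is therefore spanned by the traceless diagonal matrices and some of the matrix units $E_{kl}$. Some $E_{ij}$ with $i\ne j$ is missing. Let $V$ be spanned by $e_j$ and those $e_k$ for which $E_{kj}\in\mathfrak l$. Since $\mathfrak l$ is closed under brackets, $V$ is invariant under the identity component $L^\circ$. It is a proper nonzero coordinate subspace, as $e_i\notin V$.

Fix $a=\diag(a_1,\dots,a_n)\in A$ with $a_1>\dots>a_n$. The orbit map $L/\operatorname{Stab}_L(y)\to Ly$ is a Borel isomorphism, so we may apply Poincar\'e recurrence in $L/\operatorname{Stab}_L(y)$. We find a transcendental $g$, a sequence of integers $k\to\infty$, and elements $u_k\in L^\circ$ tending to the identity, such that $a^kg\Gamma=u_kg\Gamma$. The element
$$\gamma_k=g^{-1}u_k^{-1}a^kg\in\Gamma$$
preserves $g^{-1}V$.

The trace of $\gamma_k$ on the $l$th exterior power is $(1+o(1))(a_1\cdots a_l)^k$. So its eigenvalues are $(1+o(1))a_l^k$, and for large $k$ they have distinct absolute values. Thus $g^{-1}V$ is a sum of eigenlines of $\gamma_k$. These are also the eigenlines of any power of $\gamma_k$, and some power lies in $\Gamma_h$. Hence $g^{-1}V$ is defined over $\overline\Q$, a contradiction.
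\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $h$ be as in \S\ref{rays}. Conjugate lattices give isomorphic actions, so we may assume that $\Gamma$ is commensurable with $\Gamma_h$. Then $\Gamma_1=\Gamma\cap\Gamma_h$ has finite index in both $\Gamma$ and $\Gamma^\pm$.

Lift the measure $\nu$ of Proposition \ref{mass} to the finite cover $G^\pm/\Gamma_1$ of $\cX$. Move the component of determinant $-1$ onto $G/\Gamma_1$ by the matrix $\diag(-1,1,\dots,1)$, which commutes with $A$, and then project to $G/\Gamma$. Transcendence is preserved by left multiplication by this matrix and by right multiplication by $\Gamma^\pm$. So we obtain a finite $a(\Z^{n-1})$-invariant measure on $G/\Gamma$ which gives positive mass to a set $Z'$, where $Z'$ is the image of a compact set of transcendental matrices of box dimension zero.

Averaging over $a([0,1]^{n-1})$ gives an $A$-invariant measure for which $AZ'$ has positive mass. One of its ergodic components $\mu$ satisfies $\mu(AZ')=1$. Since $Z'$ has box dimension zero, $AZ'$ has Hausdorff dimension $n-1$. In particular $\mu$ is not the Haar measure. Left multiplication by $A$ preserves transcendence, so Lemma \ref{noorbit} shows that $\mu$ is exotic.

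Finally, let $n$ be odd, and let $h'\in\GL_n(K)$ be any Hermitian matrix. By Landherr's theorem \cite[Chapter 10]{Scha}, nondegenerate Hermitian forms over the real quadratic field $K$ are classified by their dimension and their determinant in $\Q^\times$ modulo norms. Multiplying a form by $c\in\Q^\times$ multiplies this class by $c^n$, which equals $c$ modulo norms. So $h'=c\,\gamma^*h\gamma$ for some $c\in\Q^\times$ and $\gamma\in\GL_n(K)$. Then $\Gamma_{h'}$ is commensurable with $\gamma^{-1}\Gamma_h\gamma$, and $\gamma$ is a real multiple of an element of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
By Margulis' arithmeticity theorem and the classification of $\Q$-forms, every non-uniform lattice in $\SL_3(\R)$ has a conjugate commensurable either with $\SL_3(\Z)$, or with $\Gamma_h$ for some real quadratic field $K$ and some Hermitian $h\in\GL_3(K)$; see \cite[Chapters 6 and 18]{Mo}. In the second case Theorem \ref{general} applies.
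\end{proof}

\section{Concluding remarks}\label{remarks}

\subsection{Entropy}
Every $a\in A$ has zero entropy with respect to our measures, in agreement with \cite{EL}. To see this, let $B\subset A$ be compact. Since $Z'$ has box dimension zero and $a$ commutes with $B$, the set $BZ'$ can be covered by $e^{o(k)}$ Bowen balls of length $k$ and of any fixed radius. Almost every $a$-ergodic component of $\mu$ gives positive mass to some set $BZ'$. The entropy of such a component is bounded by the exponential growth rate of these covering numbers, by the easier half of Katok's formula \cite{Ka}, whose proof does not use compactness.

\subsection{The remaining lattices}
We needed a unit $\eps>1$ to make the series \eqref{r} converge, and the relation $\sigma(\eps)=\eps^{-1}$ to make the group of changes of marking discrete. The ring $\Z$ has no such unit. Is there an exotic measure on $\SL_3(\R)/\SL_3(\Z)$, or on a compact quotient of $\SL_3(\R)$? Theorem \ref{three} shows that a proof of rigidity for $\SL_3(\Z)$ would have to use a property which fails for every other commensurability class of non-uniform lattices in $\SL_3(\R)$.

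\subsection{Bounded orbits}
The sets studied in \cite{BFKRW} come from bounded and nondense orbits. Our argument controls only a positive proportion of each orbit, and a typical horocycle makes arbitrarily long excursions into the cusp. We therefore do not expect our measures to have compact support, and we have not determined their supports. Does some quotient of $\SL_3(\R)$ carry a compactly supported exotic measure?

\end{document}
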